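\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{booktabs,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
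\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Griff}{Griff}
\newcommand{\Gb}{\overline{\Griff}{}}

\title[Griffiths groups of Fermat hypersurfaces]{Griffiths groups of infinite rank
for Fermat hypersurfaces of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X^n_m=\{x_0^m+\dots+x_{n+1}^m=0\}\subset\PP^{n+1}$ be the Fermat hypersurface of degree $m$
and odd dimension $n=2r-1$. We prove that its Griffiths group in codimension $r$ has infinite
rank if $(m-2)(n-1)\ge6$; in the remaining cases that group is known to be torsion. In
particular the Fermat threefold of every degree $m\ge5$ has a Griffiths group of infinite rank.
More strongly, in this range the Griffiths group modulo torsion is infinite modulo \emph{every}
prime $\ell$, already over $\Qbar$. Hence $CH^r(X^n_m)/\ell$ is infinite for all $\ell$,
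including $\ell=2$ and the primes dividing $m$.

The proof has three steps. First, a Fermat threefold of degree at least $5$ dominates a
threefold that carries a holomorphic $3$-form and is fibred in K3 surfaces whose periods are
squares of elliptic periods. Second, any such threefold has infinitely many cycles modulo $\ell$.
They are divisors in fibres with complex multiplication, and the fibres are chosen by prescribing
a Frobenius element and taking a canonical lift. Third, joins carry the cycles to higher
dimension. Two further K3 pencils supply the degrees $3$ and $4$.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}
Let $X^n_m\subset\PP^{n+1}$ be the Fermat hypersurface of degree $m$ and dimension $n=2r-1$.
For a smooth projective variety $X$, the Griffiths group $\Griff^r(X)$ is the group of
homologically trivial cycles of codimension $r$ modulo algebraic equivalence. Algebraically
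trivial cycles see only the Hodge types $(r,r-1)$ and $(r-1,r)$. By Griffiths' residue calculus
\cite{Griffiths}, $H^n(X^n_m)$ has other Hodge types exactly when
\begin{equation}\label{eq:range}
(m-2)(n-1)\ge6,
\end{equation}
that is, for $m\ge5$, $n\ge3$, for $m=4$, $n\ge5$, and for $m=3$, $n\ge7$. The conjectures of
Beilinson and Bloch \cite{Bloch} relate ranks of cycle groups over number fields to zeros of
$L$-functions, and lead one to expect Griffiths groups of infinite rank over $\Qbar$ in this
range.

Two mechanisms account for the classical examples of infinite rank. The first is
\emph{deformation}. Following Griffiths \cite{Griffiths}, it was used by Clemens \cite{Clemens}
for quintic threefolds, by Albano--Collino \cite{AC} for cubic sevenfolds and by Voisin
\cite{Voisin} for Calabi--Yau threefolds. It concerns the very general member of a family, and
on a very general threefold of degree $\ge6$ in $\PP^4$ the Abel--Jacobi map has torsion image
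(Green and Voisin, see \cite{Green}). The second is Schoen's use of \emph{complex
multiplication cycles} on elliptic modular threefolds \cite{Schoen86}.

Infiniteness modulo $\ell$ rests on the work of Bloch--Esnault \cite{BE}. For the Fermat cubic
curve $E$, Schoen \cite{Schoen02} proved that $CH^2(E^3)/\ell$ is infinite for
$\ell\equiv1\bmod3$, and Scavia \cite{Scavia} extended this to $\ell>5$. Work on Fermat
varieties of higher degree has centred on one cycle, the Ceresa cycle of the Fermat curve. In
summary:
\begin{center}\footnotesize
\begin{tabular}{ll>{\raggedright\arraybackslash}p{6.6cm}}
\toprule
mechanism & source & covers\\
\midrule
deformation & \cite{Clemens,AC,Voisin} & infinite rank, very general varieties\\
CM cycles & \cite{Schoen86} & infinite rank, elliptic modular threefolds\\
Ceresa cycles under isogeny & \cite{RS,Totaro} & infinite mod $\ell$, very general abelian threefolds\\
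cycles on $E^3$ & \cite{Schoen02,Scavia} & infinite mod $\ell$ over $\Qbar$, $\ell>5$\\
a single Ceresa cycle & \cite{Harris,Bloch,Otsubo} & positive rank, Fermat Jacobians of particular degrees\\
Theorems~\ref{thm:K3}--\ref{thm:obs} $+$ joins & this paper & all $X^n_m$ satisfying \eqref{eq:range}, all $\ell$\\
\bottomrule
\end{tabular}
\end{center}
Write $\Gb^r(X)$ for $\Griff^r(X)$ modulo its torsion subgroup.

\begin{theorem}[main theorem]\label{thm:main}
Let $n=2r-1$, and consider $X^n_m$ over $\Qbar$ or over $\C$. If $(m-2)(n-1)\ge6$, then
$\Gb^r(X^n_m)/\ell$ is infinite for every prime $\ell$. Otherwise $\Gb^r(X^n_m)=0$.
\end{theorem}

\begin{corollary}\label{cor:main}
Assume \eqref{eq:range}. Then $\Griff^r(X^n_m)\otimes\Q$ is infinite-dimensional and
$CH^r(X^n_m)/\ell$ is infinite for every prime $\ell$. For $m\ge5$ the unramified cohomology
$H^3_{\mathrm{nr}}(X^3_m,\Z/\ell)$ is infinite for every prime $\ell$.
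\end{corollary}

The vanishing half of Theorem~\ref{thm:main} is classical. For some degrees divisible by $3$,
parts of the other half can be extracted from the results on $E^3$. For a Fermat threefold of
prime degree $m\ge7$ we know of no earlier proof that the rank is even positive. The use of CM
cycles is due to Schoen, as is the study of their Abel--Jacobi classes through monodromy and
Frobenius elements \cite{Schoen86,Schoen99}. The principle that a bound on coniveau forces
non-divisibility is due to Bloch and Esnault. What we add is the reduction of every Fermat
hypersurface in the range \eqref{eq:range} to a K3 fibration, and a criterion for such
fibrations (Theorem~\ref{thm:K3}). The criterion needs no Hecke operators on the base, no
computation with a particular cycle, and no hypothesis on the reduction at $\ell$.

\medskip
\noindent\emph{Notation.} Varieties are over $\Qbar\subset\C$ unless stated otherwise.
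Cohomology with coefficients in $\Z$, $\Q$ or $\C$ is that of the complex points, and other
cohomology is \'etale.

A \emph{K3 fibration} is a morphism $Y\to B_0$ from a smooth projective threefold to a smooth
projective curve whose general fibre is birational to a K3 surface. Given a smooth connected
curve $B$ and a non-constant map $B\to B_0$ avoiding the critical values, $Y_b$ denotes the
fibre over the image of $b\in B$. We call the fibration \emph{modular} if, for some such $B$,
there is a non-isotrivial elliptic curve $\cE\to B$ such that the local system $H^2(Y_b,\C)$
contains a copy of $\Sym^2H_1(\cE_b,\C)$. The curve $B$ may be any cover of the $j$-line.

For a smooth projective threefold $Y$ and a prime $\ell$, put $H=H^3(Y,\Z_\ell(2))$ and let
\[
\rho\colon H\otimes\QZ\longrightarrow\cH:=H^3\bigl(\Qbar(Y),\QZ(2)\bigr)
\]
be the restriction to the generic point. Define
\[
P=\{h\in H:\ \rho(h\otimes\ell^{-\nu})=0\text{ for all }\nu\},\qquad\Lambda=H/P.
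\]
The submodule $P$ is saturated, so $\Lambda$ is a free $\Z_\ell$-module of finite rank. We write
$\bar h$ for the image of $h$ in $\Lambda$. If $Y$ has a model over a number field $k$, then
$\Gal(\Qbar/k)$ acts compatibly on $H$, $\cH$ and $\Lambda$.

Finally, $\kappa=(k_j)$ is one of $(4)$, $(3,2)$, $(2,2,2)$. Thus
$\Pi=\prod_j\PP^{k_j-1}$ and $Z_{\kappa,m}=\prod_jX^{k_j-1}_m$ are threefolds. With homogeneous
coordinates $u_{j1},\dots,u_{jk_j}$ on the $j$th factor of $\Pi$, we have the anticanonical pencil
\[
S_t:\qquad\prod_{j,i}u_{ji}=t\prod_j(u_{j1}+\dots+u_{jk_j})^{k_j}.
\]
For a non-constant $\tau\in\Qbar(s)$, let $Y_\tau\to\PP^1_s$ be a projective resolution of the
total space of the family $S_{\tau(s)}$ which is an isomorphism over its smooth locus.

\medskip
\noindent\emph{Symbols at a glance.}
\begin{center}\small
\begin{tabular}{l>{\raggedright\arraybackslash}p{10.6cm}}
\toprule
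$\Gb^r$ & the Griffiths group modulo torsion\\
$H$, $\Lambda$ & $H^3(Y,\Z_\ell(2))$ and its quotient visible at the generic point\\
$S_t$, $Y_\tau$ & a K3 pencil and its pullback along $t=\tau(s)$\\
$Z_{\kappa,m}$ & $X^3_m$, $X^2_m\times X^1_m$ or $(X^1_m)^3$\\
$V$, $A$ & the local system $H_1(\cE_b,\Z)$ and its trace-zero endomorphisms (\S\ref{sec:K3})\\
$\cV$ & an extension of $A\otimes\Z_\ell$ by $\Lambda$, built from $H^3(Y\smallsetminus Y_b)$ (\S\ref{sec:K3})\\
\bottomrule
\end{tabular}
\end{center}
\medskip

\begin{theorem}[K3 criterion]\label{thm:K3}
Let $Y$ be a smooth projective threefold with a modular K3 fibration and with
$H^0(Y,\Omega^3)\ne0$. Then $\Gb^2(Y)/\ell$ is infinite for every prime $\ell$.
\end{theorem}

It rests on two statements about arbitrary threefolds. The first takes the place of the
Bloch--Esnault theorem, which assumes good reduction and a condition such as ordinarity.

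\begin{theorem}[non-vanishing at the generic point]\label{thm:gen}
If $H^0(Y,\Omega^3)\neq0$, then $\Lambda\ne0$ for every prime $\ell$.
\end{theorem}

\begin{theorem}[Galois obstruction to divisibility]\label{thm:obs}
Let $Y$ have a model over a number field $k$. There is an integer $c\ge0$, depending only on $Y$
and $\ell$, with the following property. Let $z$ be a one-cycle supported on a divisor
$T\subset Y$, and let $x\in H^3(Y\smallsetminus T,\Z_\ell(2))$ have the class of $z$ as its
boundary in $H^4_T(Y,\Z_\ell(2))$. Suppose that $\sigma\in\Gal(\Qbar/k)$ preserves $T$, acts
trivially on $\Lambda/\ell^{\nu+c}$, and satisfies $\sigma x-x=h|_{Y\smallsetminus T}$ with
$h\in H$. If $\ell^{2c}\bar h\notin\ell^\nu\Lambda$, then $z\otimes\ell^{-\nu}\neq0$ in
$CH^2(Y)\otimes\QZ$.
\end{theorem}

The link with Fermat varieties is the following.

\begin{proposition}[three pencils]\label{prop:pencil}
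For each $\kappa$ and each non-constant $\tau$, the map $Y_\tau\to\PP^1$ is a modular K3
fibration. If $m>\max_jk_j$, then $Y_{s^m}$ is rationally dominated by $Z_{\kappa,m}$ and has a
nonzero holomorphic $3$-form.
\end{proposition}

Two further classes of examples come with the proof. The second contains the smooth members
of the Dwork pencil of quintics with algebraic parameter.

\begin{corollary}\label{cor:more}
The group $\Gb^2(X)/\ell$ is infinite for every prime $\ell$ when $X$ is
\begin{enumerate}
\item[(i)] the triple product $(X^1_m)^3$ of the Fermat curve of any degree $m\ge3$; or
\item[(ii)] a smooth hypersurface
$x_0^m+\dots+x_3^m=\sum_{0\le i\le m/4}c_i\,(x_0x_1x_2x_3)^i\,x_4^{m-4i}$ in $\PP^4$, with
$m\ge5$ and $c_i\in\Qbar$.
\end{enumerate}
\end{corollary}

\medskip
\noindent\emph{Inputs (summary).} All results are unconditional and use no machine computation.
The statements quoted from $p$-adic Hodge theory, arithmetic and the theory of motives are
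collected as (A1)--(A6) in Appendix~\ref{app:cited}.

\section{The three pencils are modular (Proposition~\ref{prop:pencil})}\label{sec:pencil}

\begin{proof}
\emph{The quotient map.} Write an affine part of $X^{k-1}_m$ as $x_1^m+\dots+x_k^m=1$. For
$m>k$ the form $dx_1\wedge\dots\wedge dx_{k-1}/x_k^{m-1}$ is regular on $X^{k-1}_m$, by
adjunction. An element $(\zeta_i)\in\mu_m^k$ multiplies it by $\prod\zeta_i$.

Let $m>\max k_j$, let $x_{ji}$ be the resulting affine coordinates on $Z=Z_{\kappa,m}$, and let
$\Delta\subset\prod_j\mu_m^{k_j}$ be the subgroup defined by $\prod\zeta_{ji}=1$. The product of
the forms above is $\Delta$-invariant. So every smooth projective model of $Z/\Delta$ has a
nonzero holomorphic $3$-form. The invariants of $\Delta$ are generated by $u_{ji}=x_{ji}^m$ and
$s=\prod x_{ji}$, and the affine part of $Z/\Delta$ is
\[
\sum_iu_{ji}=1\quad\text{for all }j,\qquad\prod_{j,i}u_{ji}=s^m.
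\]
Its fibre over a general $s$ is a dense open subset of $S_{s^m}$. Thus $Z/\Delta$ is birational
to $Y_{s^m}$, which proves the last assertion.

\emph{The fibres.} The pencil has no fixed component, so a general member $S=S_t$ is reduced. It
is anticanonical in $\Pi$, so $\omega_S\cong\cO_S$, $H^0(\cO_S)=\Qbar$ and $H^1(\cO_S)=0$. Let
$\varpi\colon\tilde S\to S$ be a resolution. Dividing the $3$-form just found by $ds$ and
restricting to a general fibre gives a nonzero holomorphic $2$-form on $\tilde S$. Hence the
subsheaf $\varpi_*\omega_{\tilde S}\subset\omega_S$ contains a generator, and equals $\omega_S$.
By Kempf's criterion $S$ is normal with rational singularities, which are rational double points
since $S$ is Gorenstein. Its minimal resolution is therefore a K3 surface.

\emph{A period.} In the chart of $\Pi$ where the last coordinate of each factor is $1$, call the
remaining coordinates $w_1,w_2,w_3$. The equation of $S_t$ becomes $w_1w_2w_3=t\,\Psi(w)$, where
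$\Psi$ is the dehomogenization of $\prod_j(\sum_iu_{ji})^{k_j}$. A generator of $\omega_{S_t}$ is
\[
\omega_t=\operatorname{Res}\frac{dw_1\wedge dw_2\wedge dw_3}{w_1w_2w_3-t\,\Psi(w)}.
\]
For $|t|$ small and $|w_1|=|w_2|=1$, Rouch\'e's theorem gives exactly one root $w_3$ in the unit
disc, and it is simple. These points form a $2$-torus $\gamma_t$ in the smooth locus of $S_t$,
which lifts to the corresponding fibres of $Y_\tau$. By the residue theorem,
$(2\pi i)^{-2}\int_{\gamma_t}\omega_t$ is, up to sign, the constant term of
$\sum_e t^e(\Psi/w_1w_2w_3)^e$. This equals
\[
\sum_{e\ge0}\ \prod_j\frac{(k_je)!}{e!^{k_j}}\ t^e
={}_3F_2\bigl(a,\tfrac12,1-a;\,1,1;\,Ct\bigr),
\]
with $a$ and $C$ as in the table.
\begin{center}\small
\begin{tabular}{llll}
\toprule
$\kappa$ & $a$ & $C$ & $\cE_x$\\
\midrule
$(4)$ & $1/4$ & $256$ & $\eta^2=\xi(\xi^2+2\xi+x)$\\
$(3,2)$ & $1/3$ & $108$ & $\eta^2+3\xi\eta+x\eta=\xi^3$\\
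$(2,2,2)$ & $1/2$ & $64$ & $\eta^2=\xi(\xi-1)(\xi-x)$\\
\bottomrule
\end{tabular}
\end{center}
Clausen's formula and Gauss' quadratic transformation \cite[(16.12.2), (15.8.18)]{DLMF} give,
for small $x$,
\begin{equation}\label{eq:clausen}
{}_3F_2\bigl(a,\tfrac12,1-a;\,1,1;\,4x(1-x)\bigr)={}_2F_1(a,1-a;\,1;\,x)^2 .
\end{equation}
Up to a nonzero constant, ${}_2F_1(a,1-a;1;x)$ is the classical period of the invariant
differential of $\cE_x$ over the cycle vanishing at $x=0$. Each family $\cE_x$ is non-isotrivial.

\emph{Modularity.} Let $B$ be a small enough dense open subset of a component of the curve
$C\tau(s)=4x(1-x)$. Integrating $\omega_t$ maps the local system $H_2(Y_b,\C)$ onto a local
system $\mathcal P$ of holomorphic functions on $B$. Products of two periods of $\cE_x$ span
another local system of functions. Since the period ratio is not constant, it is isomorphic to
$\Sym^2H_1(\cE_b,\C)$, which is irreducible. By \eqref{eq:clausen} it shares a nonzero germ with
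$\mathcal P$, so it is contained in $\mathcal P$. Thus $\Sym^2H_1(\cE_b,\C)$ is a subquotient of
$H_2(Y_b,\C)\cong H^2(Y_b,\C)$. By semisimplicity \cite[4.2.6]{Deligne} it is a subsystem.
\end{proof}

\section{Non-vanishing at the generic point (Theorem~\ref{thm:gen})}\label{sec:gen}

\begin{proof}
Embed $\Qbar$ in $\C_\ell$, regard $Y$ as a rigid variety over $\C_\ell$, and ignore Tate twists.
Fix a dense affine open subset $Y_0\subset Y$. Being smooth, it contains a closed polydisc of
dimension $3$ as an open subspace. So it contains the affinoid torus $\mathbb T$ with ring of
integral functions
\[
R=\cO_{\C_\ell}\langle t_1^{\pm1},t_2^{\pm1},t_3^{\pm1}\rangle .
\]
For $g\in R$ of Gauss norm $1$, let $R_g$ be the $\ell$-adic completion of $R[1/g]$, and let
$\mathbb T_g=\{|g|=1\}\subset\mathbb T$ be its generic fibre. By (A2) there are identifications
\[
H^3(\mathbb T_{g,\text{pro\'et}},\widehat\cO)=R_g[1/\ell],
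\]
compatible with restriction from $\mathbb T=\mathbb T_1$, under which the image of
$H^3(\mathbb T_{g,\text{pro\'et}},\widehat\cO^+)$ lies in $\ell^{-2}R_g$. The map of sheaves
$\widehat\Z_\ell\to\widehat\cO^+$ therefore induces a $\Z_\ell$-linear map
$\theta\colon H\to R[1/\ell]$.

The map $\theta$ is not zero. Indeed, by (A1) the Hodge--Tate map
$H\otimes\C_\ell\to H^0(Y_{\C_\ell},\Omega^3)$ is surjective. Its composite with the injective
restriction to $H^0(\mathbb T,\Omega^3)$ factors through
$H^3(\mathbb T_{\text{pro\'et}},\widehat\cO)$.

It remains to show that $\theta(P)=0$. Let $h\in P$ and $\nu\ge1$. There is a dense Zariski open
$U\subset Y_0$ on which $h\otimes\ell^{-\nu}$ vanishes. The map
$H^3(U,\Z_\ell)\otimes\QZ\to H^3(U,\QZ)$ is injective, so $h|_U=\ell^\nu h'+h''$ with
$h',h''\in H^3(U,\Z_\ell)$ and $h''$ torsion. Take a nonzero regular function on $Y_0$ vanishing
outside $U$. Its restriction to $\mathbb T$ is nonzero, and a scalar multiple $g$ of it has Gauss
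norm $1$. Then $\mathbb T_g\subset U$, so $\theta(h)\in\ell^{\nu-2}R_g$. The map $R\to R_g$ is an
isometry, because $R$ modulo the maximal ideal of $\cO_{\C_\ell}$ is a domain. Hence
$\theta(h)\in\ell^{\nu-2}R$. As $\nu$ is arbitrary, $\theta(h)=0$.
\end{proof}

\section{The Galois obstruction (Theorem~\ref{thm:obs})}\label{sec:obs}

\begin{proof}
By the definition of $P$, the map $\rho$ factors through
$\bar\rho\colon\Lambda\otimes\QZ\to\cH$. The kernel of $\bar\rho$ is finite. Otherwise it would
contain a copy of $\QZ$, hence all $\lambda\otimes\ell^{-\nu}$ for some nonzero
$\lambda\in\Lambda$, against the definition of $P$. Choose $c$ so that $\ell^c$ kills both
$\ker\bar\rho$ and the torsion of $H^4(Y,\Z_\ell(2))$.

Suppose that $z\otimes\ell^{-\nu}=0$. Then $\ell^iz=\ell^{i+\nu}w$ in $CH^2(Y)$ for some $i$ and
$w$. This relation already holds in $CH_1(D)$ for some divisor $D\supset T$. The cycle class with
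supports factors through $CH_1(D)$, so the boundary of
$x\otimes\ell^{-\nu}=\ell^ix\otimes\ell^{-i-\nu}$ in $H^4_D(Y,\QZ(2))$ is zero. Therefore the image
$\xi\in\cH$ of $x\otimes\ell^{-\nu}$ comes from $H^3(Y,\QZ(2))$.

The cokernel of $H\otimes\QZ\to H^3(Y,\QZ(2))$ is the torsion of $H^4(Y,\Z_\ell(2))$. Hence
\[
\ell^c\xi=\bar\rho(y)\qquad\text{for some }y\in\Lambda\otimes\QZ .
\]
From $\ell^\nu\xi=0$ we get $\ell^\nu y\in\ker\bar\rho$, so $\ell^{\nu+c}y=0$. By hypothesis
$\sigma$ then fixes $y$, and
\[
0=\ell^c(\sigma\xi-\xi)=\bar\rho(\ell^c\bar h\otimes\ell^{-\nu}).
\]
It follows that $\ell^{2c}\bar h\otimes\ell^{-\nu}=0$, that is,
$\ell^{2c}\bar h\in\ell^\nu\Lambda$.
\end{proof}

\section{The K3 criterion (Theorem~\ref{thm:K3})}\label{sec:K3}

We have to produce triples $(z,x,\sigma)$ to which Theorem~\ref{thm:obs} applies. This takes four
steps. Endomorphisms of $\cE_b$ give divisors on $Y_b$ (Lemma~\ref{lem:iota}). The classes $x$
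form a non-split extension of local systems (Lemma~\ref{lem:nonsplit}). Its monodromy contains
translations (Lemma~\ref{lem:trans}). A translation is realized by a Frobenius element at a CM
point (Lemma~\ref{lem:CM}).

Fix $\ell$, and take $B$ and $\cE$ as in the definition of a modular fibration. We may shrink $B$
or replace it by a finite cover, and we assume that it is affine. Put $\cS=Y\times_{B_0}B$, with
projections $f\colon\cS\to B$ and $g\colon\cS\to Y$. Fix $b_0\in B(\Qbar)$ and put
$\pi=\pi_1(B(\C),b_0)$. The fibres $Y_b$ are blow-ups of K3 surfaces, so their integral
cohomology is torsion-free and vanishes in odd degrees.

Let $\cR=R^2f_*\Z(1)$. Let $V$ be the local system $H_1(\cE_b,\Z)$, and let
$A\subset\End(V)$ consist of the endomorphisms of trace zero. Since $\cE$ is non-isotrivial, the
image of $\pi$ has finite index in $SL(V_{b_0})$. In particular $A_\Q\cong\Sym^2V_\Q$ is an
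absolutely irreducible local system. A subscript $\ell$ denotes tensor product with $\Z_\ell$.

\begin{lemma}[divisors from endomorphisms]\label{lem:iota}
After shrinking $B$ and passing to a finite cover, there is an injective morphism of variations
of Hodge structure $\iota\colon A\to\cR$ with the following properties.
\begin{enumerate}
\item[(i)] There is an orthogonal decomposition $\cR_\Q=\iota A_\Q\oplus\cN$, where $\cN$ is
spanned by classes of divisors on $\cS$.
\item[(ii)] The Gysin map $\cR_b\to H^4(Y,\Z(2))$ vanishes on $\iota A_b$.
\item[(iii)] All the varieties and maps above have models over a number field $k$ for which
$\iota\colon A_\ell\to\cR_\ell$ is a morphism of lisse sheaves on $B_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $I=\Hom_\pi(A_\Q,\cR_\Q)$ is nonzero by modularity. By the theorem of the fixed part
\cite[4.1.2]{Deligne} it carries a Hodge structure for which the injection
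$I\otimes A_\Q\to\cR_\Q$ is a morphism. Both $A$ and $\cR$ have exactly the types $(1,-1)$,
$(0,0)$, $(-1,1)$, and the outer ones have multiplicity one. So $I$ is of type $(0,0)$ and of
dimension one. Let $\iota$ be an integral generator.

The pullback of the intersection form by $\iota$ is $\pi$-invariant, so it is a multiple of the
trace form. It is nonzero, because $\iota A_\C$ contains $H^{2,0}$ and $H^{0,2}$. Hence
$\cR_\Q=\iota A_\Q\oplus\cN$, where the orthogonal complement $\cN$ has type $(0,0)$. By the
Lefschetz $(1,1)$ theorem on a very general fibre, $\cN$ is spanned by divisors on the geometric
generic fibre. These spread out over a finite cover of an open subset of $B$. This proves (i).

The Gysin map has constant target and $A_\Q$ has no constant quotient. So the image of $\iota A$
is torsion, and (ii) holds after multiplying $\iota$ by an integer.

For (iii), the Galois group of a field of definition acts on the line $I\otimes\Q_\ell$ by a
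character. The trace form and the intersection form are both Galois-invariant, so the square of
this character is trivial. A quadratic extension removes it.
\end{proof}

The map $(g,f)$ embeds $\cS$ in $Y\times B$ as a divisor smooth over $B$. By relative purity the
groups $H^3(Y\smallsetminus Y_b,\Z_\ell(2))$ are the stalks of a lisse sheaf on $B_k$, and the
Gysin sequence
\[
0\to H\to H^3(Y\smallsetminus Y_b,\Z_\ell(2))\to\cR_{\ell,b}\to H^4(Y,\Z_\ell(2))
\]
is an exact sequence of lisse sheaves. Pull it back along $\iota$, using
Lemma~\ref{lem:iota}(ii), and divide by $P$. We obtain an exact sequence of lisse sheaves
on $B_k$,
\begin{equation}\label{eq:ext}
0\longrightarrow\Lambda\longrightarrow\cV\longrightarrow A_\ell\longrightarrow0 .
\end{equation}

\begin{lemma}[non-splitting]\label{lem:nonsplit}
The sequence \eqref{eq:ext}, tensored with $\Q$, does not split as a sequence of $\pi$-modules.
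\end{lemma}

\begin{proof}
Lefschetz duality identifies the Gysin sequence with
\[
0\to H_3(Y)\to H_3(Y,Y_b)\to H_2(Y_b)\to H_2(Y).
\]
Transporting a relative cycle around a loop in $B$ adds to it the chain swept out by its
boundary. So the connecting map in the homology of $\pi$ for the pullback of this sequence along
$\iota$ is, up to sign, the composite
\[
H_1(B,A_\Q)\xrightarrow{\ \iota\ }H_1(B,\cR_\Q)=H_3(\cS,\Q)\xrightarrow{\ g_*\ }H_3(Y,\Q)
=H^3(Y,\Q).
\]
Let $W$ be its image. If \eqref{eq:ext} were rationally split, $W$ would lie in $P\otimes\Q$.

Let $N\subset H^3(Y,\Q)$ be the sub-Hodge structure of classes that vanish on some dense Zariski
open subset. Clearly $N\subset P\otimes\Q$. We claim that $W+N=H^3(Y,\Q)$. Together with a
splitting this would give $\Lambda=0$, contrary to Theorem~\ref{thm:gen}.

Let $\alpha\in H^3(Y,\Q)$ be orthogonal to $W$. Then $g^*\alpha\in H^3(\cS,\Q)=H^1(B,\cR_\Q)$ lies
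in $H^1(B,\cN)$. By Lemma~\ref{lem:iota}(i) it is a sum of classes $f^*\beta\cup[D]$ with $D$ a
divisor, so it vanishes at the generic point of $\cS$. Since $g$ is dominant and generically
finite, taking the trace gives $\alpha\in N$. Thus $W^\perp\subset N$, that is,
$W\supset N^\perp$.

If $L$ is an ample class, then $N\supset L\cup H^1(Y,\Q)$. So $N$ is the orthogonal sum of
$L\cup H^1(Y,\Q)$ and a sub-Hodge structure of primitive cohomology. By the Hodge--Riemann
relations the intersection form is nondegenerate on both. Hence $N+N^\perp=H^3(Y,\Q)$, and the
claim follows.
\end{proof}

Let $G$ be the closure of the image of $\pi$ in $\Aut(\cV_{b_0})\times\Aut(V_{\ell,b_0})$, and
let $K$ be the kernel of its projection to the second factor. An element of $K$ acts trivially
on $\Lambda$ and on $A_\ell$. It is therefore a \emph{translation}
$\tilde v\mapsto\tilde v+\varphi(v)$, where $v\in A_{\ell,b_0}$ is the image of $\tilde v$ and
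$\varphi\in A_{\ell,b_0}^\vee\otimes\Lambda$. We identify it with $\varphi$.

\begin{lemma}[translations]\label{lem:trans}
There is a nonzero $\lambda\in\Lambda$ such that $K\supset A_{\ell,b_0}^\vee\otimes\lambda$.
\end{lemma}

\begin{proof}
The group $G/K$ is open in $SL_2(\Z_\ell)$. Its continuous finite-dimensional representations
over $\Q_\ell$ are semisimple, because it is compact with semisimple Lie algebra. So $K\ne0$ by
Lemma~\ref{lem:nonsplit}. Now $K$ is a closed subgroup of $A_{\ell,b_0}^\vee\otimes\Lambda$, hence
a $\Z_\ell$-submodule, and it is stable under $G$. The group $G$ acts trivially on $\Lambda$ and
absolutely irreducibly on $A^\vee_{\ell,b_0}\otimes\Q$. Therefore
$K\otimes\Q=A_{\ell,b_0}^\vee\otimes\Lambda'$ for a nonzero subspace
$\Lambda'\subset\Lambda\otimes\Q$. Take for $\lambda$ a sufficiently divisible nonzero element
of $\Lambda'$.
\end{proof}

\begin{lemma}[CM points with prescribed Frobenius]\label{lem:CM}
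Let $e\ge1$ and let $k'/k$ be a finite Galois extension. There are a point $b\in B(\Qbar)$, a
Hodge class $v\in A_b$ and an element $\sigma\in\Gal(\Qbar/k')$ such that:
\begin{enumerate}
\item[(i)] $\sigma$ fixes $b$ and $v$, and acts trivially on $\Lambda/\ell^e$;
\item[(ii)] every lift $\tilde v\in\cV_b$ of $v$ satisfies
$\sigma\tilde v-\tilde v\equiv\varepsilon\lambda'\pmod{\ell^e\Lambda}$, where
$\varepsilon\in\Z_\ell\smallsetminus\ell^2\Z_\ell$ and $\lambda'$ is the image of $\lambda$ under
an automorphism of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A monodromy element.} Choose a basis of $V_{b_0}$. Put
$\mathsf n=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in A_{b_0}$, and let
$\mathsf n^\vee\in A_{b_0}^\vee$ be the upper right matrix entry. Some element of $\pi$ acts on
$V_{b_0}$ as $1+d\,\mathsf n$ with $d\ge1$. A suitable power $\gamma_1$ of it acts trivially on
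$\cV_{b_0}/\ell^e$, and acts on $V_{b_0}$ as $1+\ell^iu\,\mathsf n$ with $i\ge2$ and $u$ prime to
$\ell$. Let $\gamma\in G$ be the product of $\gamma_1$ and the translation
$\mathsf n^\vee\otimes\lambda\in K$. Then
\begin{equation}\label{eq:gamma}
\gamma=1+\ell^iu\,\mathsf n\ \text{ on }V_{\ell,b_0},\qquad
\gamma\tilde v=\tilde v+\mathsf n^\vee(v)\lambda\ \text{ on }\cV_{b_0}/\ell^e .
\end{equation}
Let $Q$ be the image of $\pi_1^{\text{\'et}}(B_k,b_0)$ in the finite group
\[
\Aut(\cV_{b_0}/\ell^e)\times\Aut(V_{b_0}/\ell^{i+2})\times\Gal(k'/k).
\]
Since $\gamma$ comes from the geometric fundamental group, it defines an element of $Q$ whose
last component is trivial.

\emph{A point over a finite field.} Choose an integral scheme $\cB$ of finite type over
$\Z[1/\ell]$ whose generic fibre is a dense open subset of $B_k$. Shrinking $\cB$, we may assume
that $\cE$ and the connected finite \'etale cover with group $Q$ extend over it, and that the
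$j$-invariant $\cB\to\mathbb A^1_\Z$ is \'etale. By (A3) some closed point $\mathfrak b$ of $\cB$,
with residue field $\F_q$, has Frobenius conjugate to $\gamma$ in $Q$. In a suitable basis of the
Tate module, the Frobenius endomorphism $F$ of $\cE_{\mathfrak b}$ then satisfies
\begin{equation}\label{eq:F}
F\equiv1+\ell^iu\,\mathsf n\pmod{\ell^{i+2}} .
\end{equation}
The curve $\cE_{\mathfrak b}$ is ordinary. Otherwise a power of $F$ would be scalar. Since
$F\equiv1\bmod\ell^2$, the $\ell$-adic logarithm would show that $F$ is scalar, contrary to
\eqref{eq:F}.

\emph{Its canonical lift.} Let $j_0\in W(\F_q)$ be the $j$-invariant of the canonical lift of
$\cE_{\mathfrak b}$, as in (A4). As $j$ is \'etale, $\mathfrak b$ lifts to a point
$b\in\cB(W(\F_q))$ with $j(b)=j_0$. Thus $\cE_b$ has complex multiplication, and $j_0$ and $b$ are
algebraic. Put $\Omega=W(\F_q)[1/q]$. Extend the embedding $k\to\Omega$ given by $b$ to an
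embedding $\Qbar\to\overline\Omega$, and regard $b$ as a point of $B(\Qbar)$.

Let $\sigma\in\Gal(\Qbar/k)$ be the restriction of a lift of Frobenius in
$\Gal(\overline\Omega/\Omega)$. It fixes $b$, and its image in $Q$ is conjugate to $\gamma$. In
particular $\sigma$ is trivial on $k'$ and on $\Lambda/\ell^e$. Choose an \'etale path in $B_k$
from $b$ to $b_0$ along which this image becomes $\gamma$ itself, and use it to identify the
stalks at the two points. The identification respects \eqref{eq:ext} and the inclusion
$A_\ell\subset\End(V_\ell)$, and it induces an automorphism of $\Lambda$.

\emph{The Hodge class.} Reduction embeds the geometric endomorphism algebra of $\cE_b$ in that of
$\cE_{\mathfrak b}$. Both are quadratic fields, so they coincide. Hence $F$ is a Hodge
endomorphism of $V_b\otimes\Q$, and $\sigma$ acts on $V_{\ell,b}$ as $F$. The element
$(2F-\tr F)/\ell^i$ is a Hodge class in $A_b\otimes\Q$. By \eqref{eq:F} it lies in $A_{\ell,b}$
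and is congruent to $2u\,\mathsf n$ modulo $\ell^2$. Multiply it by an integer prime to $\ell$ to
obtain $v\in A_b$.

The element $\sigma$ acts on $A_{\ell,b}$ by conjugation with $F$, so it fixes $v$. Moreover
$\varepsilon=\mathsf n^\vee(v)$ is congruent to twice a unit modulo $\ell^2$, so it is not
divisible by $\ell^2$. Now (ii) follows from \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K3}]
Take $c$ from Theorem~\ref{thm:obs} and $\lambda$ from Lemma~\ref{lem:trans}. Choose $\nu$ with
$\ell^{2c+1}\lambda\notin\ell^\nu\Lambda$, and put $e=\nu+c$. We construct data
$(b_j,v_j,\sigma_j,z_j,x_j)$ for $j=1,2,\dots$ by induction.

Suppose they are given for $i<j$. By continuity of the Galois action there is a finite Galois
extension $k_j/k$ such that every $\sigma\in\Gal(\Qbar/k_j)$ fixes $b_i$ and $z_i$ and satisfies
$\sigma x_i-x_i\in\ell^eH$, for all $i<j$. Let $b_j,v_j,\sigma_j$ be given by
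Lemma~\ref{lem:CM} with $k'=k_j$. By the Lefschetz $(1,1)$ theorem, $\iota(v_j)$ is the class of
a divisor $z_j$ on $Y_{b_j}$. It can be taken over $\Qbar$, because the N\'eron--Severi group does
not grow from $\Qbar$ to $\C$. By Lemma~\ref{lem:iota}(ii), $z_j$ is homologically trivial on
$Y$, and there is a class $x_j\in H^3(Y\smallsetminus Y_{b_j},\Z_\ell(2))$ with residue
$\iota(v_j)$.

For $i<j$, apply Theorem~\ref{thm:obs} to
\[
T=Y_{b_i}\cup Y_{b_j},\qquad z=z_j-z_i,\qquad x=x_j-x_i,\qquad\sigma=\sigma_j .
\]
Here $\sigma x-x$ is the restriction of $h=(\sigma x_j-x_j)-(\sigma x_i-x_i)\in H$. By
Lemma~\ref{lem:CM}(ii) and the choice of $k_j$, we have
$\bar h\equiv\varepsilon\lambda'\bmod\ell^e\Lambda$. By the choice of $\nu$ this gives
$\ell^{2c}\bar h\notin\ell^\nu\Lambda$. Therefore $(z_j-z_i)\otimes\ell^{-\nu}\ne0$ in
$CH^2(Y)\otimes\QZ$.

Algebraically trivial cycles form a divisible group, and tensoring with $\QZ$ kills divisible
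groups and torsion groups. Hence $z_j-z_i\notin\ell^\nu\,\Gb^2(Y)$. So the $z_j$ are pairwise
distinct in $\Gb^2(Y)/\ell^\nu$. An abelian group that is finite modulo $\ell$ is finite modulo
$\ell^\nu$, so $\Gb^2(Y)/\ell$ is infinite.
\end{proof}

\section{Transport to the Fermat hypersurfaces (Theorem~\ref{thm:main})}\label{sec:transport}

Call an abelian group \emph{large} if it is infinite modulo every prime.

\begin{lemma}[retracts]\label{lem:retract}
Let $\alpha\colon M\to M'$ and $\beta\colon M'\to M$ be homomorphisms of abelian groups, with $M$
torsion-free and $\beta\alpha=d\cdot\mathrm{id}$ for an integer $d\neq0$. If $M$ is large, so is
$M'$. In particular, if $Z\dashrightarrow Y$ is a dominant rational map of smooth projective
threefolds and $\Gb^2(Y)$ is large, then $\Gb^2(Z)$ is large.
\end{lemma}

\begin{proof}
Let $\ell^i$ be the exact power of $\ell$ dividing $d$. Multiplication by $d$ embeds $M/\ell$ in
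$M/\ell^{i+1}$, and its image lies in that of $M'/\ell^{i+1}$. So $M'/\ell^{i+1}$ is infinite, and
hence so is $M'/\ell$.

For the last statement, resolve the map by blowing up points and smooth curves on $Z$. By the
blow-up formula this does not change $\Griff^2(Z)$. Pullback followed by pushforward is then
multiplication by the degree.
\end{proof}

\begin{lemma}[joins]\label{lem:join}
Put $n_\kappa=3,5,7$ for $\kappa=(4),(3,2),(2,2,2)$ respectively. If $m\ge3$ and
$\Gb^2(Z_{\kappa,m})$ is large, then $\Gb^r(X^n_m)$ is large for every odd
$n=2r-1\ge n_\kappa$.
\end{lemma}

\begin{proof}
We use Chow motives with rational coefficients. The motive of a smooth hypersurface is the sum
of its primitive part $\mathfrak h_{\mathrm{prim}}$ and Tate motives. Let $Z=Z_{\kappa,m}$ and
$M=\bigotimes_j\mathfrak h_{\mathrm{prim}}(X^{k_j-1}_m)$. This is a summand of $\mathfrak h(Z)$,
self-dual under Poincar\'e duality. Its complement is a sum of summands of Tate twists of motives
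of varieties of dimension at most $2$. Such varieties have torsion Griffiths groups, so
$\Griff^2(Z)\otimes\Q=\Griff^2(M)$.

Join the factors of $Z$ by (A5). This gives an injection
$H^3(M)\to H^{n_\kappa}_{\mathrm{prim}}(X^{n_\kappa}_m)$ induced by a correspondence. Joining with
a nonzero class in $H^0_{\mathrm{prim}}(X^0_m)$ raises the dimension by $2$ and preserves
injectivity. So we obtain a morphism $\phi\colon M(2-r)\to\mathfrak h(X^n_m)$ that embeds $H^3(M)$
in $H^n_{\mathrm{prim}}(X^n_m)$.

By the Hodge--Riemann relations the intersection form is nondegenerate on the image. Hence
${}^t\phi\circ\phi$ is invertible on cohomology. By (A6) it is an automorphism of $M(2-r)$, so
$\phi$ has a left inverse. Clearing denominators gives homomorphisms
$\Gb^2(Z)\to\Gb^r(X^n_m)\to\Gb^2(Z)$ whose composite is multiplication by a nonzero integer.
Apply Lemma~\ref{lem:retract}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
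By Proposition~\ref{prop:pencil}, Theorem~\ref{thm:K3} and Lemma~\ref{lem:retract},
\begin{equation}\label{eq:Z}
\Gb^2(Z_{\kappa,m})\text{ is large whenever }m>\max_jk_j .
\end{equation}
Lemma~\ref{lem:join} now shows that $\Gb^r(X^n_m)$ is large in the following cases.
\begin{center}\small
\begin{tabular}{llll}
\toprule
$\kappa$ & $Z_{\kappa,m}$ & degrees & dimensions\\
\midrule
$(4)$ & $X^3_m$ & $m\ge5$ & $n\ge3$\\
$(3,2)$ & $X^2_m\times X^1_m$ & $m\ge4$ & $n\ge5$\\
$(2,2,2)$ & $(X^1_m)^3$ & $m\ge3$ & $n\ge7$\\
\bottomrule
\end{tabular}
\end{center}
These exhaust \eqref{eq:range}. The map $\Gb^r(X)/\ell\to\Gb^r(X_\C)/\ell$ is injective, because
a relation over $\C$ spreads out over a smooth $\Qbar$-variety and can be specialized to a closed
point. So the result holds over $\C$ as well.

If \eqref{eq:range} fails, then $n=1$, or $m\le2$, or $(m,n)$ is one of $(3,3)$, $(4,3)$,
$(3,5)$. Curves, linear spaces and quadrics are trivial cases. The two threefolds are rationally
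connected, so $\Griff^2$ is torsion by \cite[Thm.~1]{BS}. On a complex cubic fivefold
$CH_0\otimes\Q=CH_1\otimes\Q=\Q$ \cite{ELV}. The resulting decomposition of the diagonal
\cite{Laterveer} makes the identity of $\Griff^3\otimes\Q$ factor through $\Griff^1\otimes\Q$ of a
threefold, which is zero. Specialization gives the same vanishing over $\Qbar$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A torsion-free abelian group of finite rank is finite modulo $\ell$, so the rank is infinite. The
group $CH^r_{\mathrm{hom}}/\ell$ surjects onto $\Gb^r/\ell$. It maps to $CH^r/\ell$ with finite
kernel, since $CH^r/CH^r_{\mathrm{hom}}$ is finitely generated. The last assertion follows from
the Bloch--Ogus exact sequence \cite{BO}
\[
H^3_{\mathrm{nr}}(X,\Z/\ell)\to CH^2(X)/\ell\to H^4(X,\Z/\ell).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:more}]
Part (i) is \eqref{eq:Z} for $\kappa=(2,2,2)$. For (ii), put $\Phi(s)=\sum c_is^i$. Smoothness at
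$(0:0:0:0:1)$ forces $c_0\ne0$. The group $\Delta\subset\mu_m^4$ of \S\ref{sec:pencil} acts on
$X$. In the chart $x_4=1$ the quotient is $\sum u_i=\Phi(s)$, $\prod u_i=s^m$. It is therefore
birational to $Y_\tau$, for $\kappa=(4)$ and the non-constant function $\tau=s^m/\Phi(s)^4$. The
residue of $dx_0\wedge\dots\wedge dx_3/(\sum x_i^m-\Phi)$ is $\Delta$-invariant, and it is regular
because $m\ge5$. Apply Proposition~\ref{prop:pencil}, Theorem~\ref{thm:K3} and
Lemma~\ref{lem:retract}.
\end{proof}

\section{Methods and provenance}\label{sec:methods}
The three pencils and the symmetric-square form of their Picard--Fuchs equations are familiar
from mirror symmetry \cite{Doran}. For $m=5$ and $\kappa=(4)$, the fibration $Y_{s^m}$ is the
Fermat member of the known fibration of the mirror quintic by mirror quartics \cite{DHNT}.
Theorems~\ref{thm:gen} and~\ref{thm:obs} adapt the method of Bloch--Esnault \cite{BE} and Schoen
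\cite{Schoen02}. Recent $p$-adic Hodge theory was applied to restriction to the generic point by
Farb--Kisin--Wolfson \cite{FKW}, whose result is used in \cite{Scavia}; the same question has
been studied by Esnault, Kisin and Petrov. Every prime is admissible here because we never need
non-vanishing modulo $\ell$ itself. The unknown exponent $c$ is absorbed by the choice of $\nu$.

The CM points come from an existence theorem, and we give no equations for the cycles $z_j$.
Nothing is claimed about Fermat hypersurfaces of even dimension, or about the rank over a fixed
number field.

\appendix
\section{The cited statements}\label{app:cited}

\begin{itemize}
\item[(A1)] \textbf{Hodge--Tate theory} (\cite[Thm.~5.1]{Scholze}, \cite[\S3]{ScholzeSurvey},
\cite[Thm.~13.3]{BMS}). For a smooth rigid variety over $\C_\ell$, the $i$th derived direct image
of $\widehat\cO$ from the pro-\'etale to the \'etale site is $\Omega^i(-i)$. If the variety $Y$ is
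also proper, then $H^i(Y,\Z_\ell)\otimes\C_\ell=H^i(Y_{\text{pro\'et}},\widehat\cO)$ and the Leray
spectral sequence degenerates. In particular the edge map to $H^0(Y,\Omega^i)(-i)$ is surjective.

\item[(A2)] \textbf{The local computation} (\cite[Lemmas~5.5, 5.6]{Scholze}, \cite[\S8]{BMS}). Let
$R$ be an $\ell$-adically complete algebra, formally \'etale over
$\cO_{\C_\ell}\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$, with generic fibre $U$. Let $R_\infty$
be the completion of the algebra obtained by adjoining all $\ell$-power roots of the $t_i$, with
its action of $\Gamma=\Z_\ell^d$. The map
$H^i_{\mathrm{cont}}(\Gamma,R_\infty)\to H^i(U_{\text{pro\'et}},\widehat\cO^+)$ has kernel and
cokernel killed by the maximal ideal of $\cO_{\C_\ell}$. The map
$\bigwedge^iR^d=H^i_{\mathrm{cont}}(\Gamma,R)\to H^i_{\mathrm{cont}}(\Gamma,R_\infty)$ is injective
with cokernel killed by $\zeta_\ell-1$. Both are functorial in $R$ for fixed coordinates. We use
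$i=d=3$; both cokernels are killed by $\ell$.

\item[(A3)] \textbf{Chebotarev's theorem} \cite[Thm.~7]{Serre}. Let $\cB$ be a normal integral
scheme of finite type over $\Z$ and of positive dimension. For a connected finite \'etale Galois
cover of $\cB$ with group $Q$, every conjugacy class of $Q$ is the Frobenius class of a closed
point.

\item[(A4)] \textbf{Canonical lifts} (Deuring, Serre--Tate; \cite[Ch.~V, \S3]{Messing}). An
ordinary elliptic curve over $\F_q$ lifts, together with all its endomorphisms, to the ring of
Witt vectors $W(\F_q)$.

\item[(A5)] \textbf{The inductive structure} (\cite{SK}, \cite{Shioda}). For $a,b\ge0$, joining
points of $X^a_m$ and $X^b_m$ by lines defines an algebraic correspondence that induces an
injection
\[
H^a_{\mathrm{prim}}(X^a_m,\Q)\otimes H^b_{\mathrm{prim}}(X^b_m,\Q)(-1)\longrightarrow
H^{a+b+2}_{\mathrm{prim}}(X^{a+b+2}_m,\Q).
\]
The blow-up of $X^{a+1}_m\times X^{b+1}_m$ along $X^a_m\times X^b_m$ maps onto $X^{a+b+2}_m$.

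\item[(A6)] \textbf{Nilpotence} \cite[Prop.~7.5]{Kimura}. On a motive in the tensor category
generated by curves, every homologically trivial endomorphism is nilpotent. By Cayley--Hamilton,
an endomorphism that is invertible on cohomology is then an automorphism. By the last sentence
of (A5) and induction, the motives of Fermat varieties lie in this category.
\end{itemize}

\begin{thebibliography}{99}
\raggedright
\bibitem{AC} A.~Albano, A.~Collino, \emph{On the Griffiths group of the cubic sevenfold}, Math.\
Ann.\ \textbf{299} (1994), 715--726.
\bibitem{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ.\
Math.\ IH\'ES \textbf{128} (2018), 219--397.
\bibitem{Bloch} S.~Bloch, \emph{Algebraic cycles and values of $L$-functions}, J.~Reine Angew.\
Math.\ \textbf{350} (1984), 94--108.
\bibitem{BE} S.~Bloch, H.~Esnault, \emph{The coniveau filtration and non-divisibility for
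algebraic cycles}, Math.\ Ann.\ \textbf{304} (1996), 303--314.
\bibitem{BO} S.~Bloch, A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann.\
Sci.\ \'Ecole Norm.\ Sup.\ (4) \textbf{7} (1974), 181--201.
\bibitem{BS} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles},
Amer.\ J.~Math.\ \textbf{105} (1983), 1235--1253.
\bibitem{Clemens} H.~Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not
finitely generated}, Publ.\ Math.\ IH\'ES \textbf{58} (1983), 19--38.
\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ.\ Math.\ IH\'ES \textbf{40}
(1971), 5--57.
\bibitem{Doran} C.~F.~Doran, \emph{Picard--Fuchs uniformization and modularity of the mirror
map}, Comm.\ Math.\ Phys.\ \textbf{212} (2000), 625--647.
\bibitem{DHNT} C.~F.~Doran, A.~Harder, A.~Y.~Novoseltsev, A.~Thompson, \emph{Calabi--Yau
threefolds fibred by mirror quartic K3 surfaces}, Adv.\ Math.\ \textbf{298} (2016), 369--392.
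\bibitem{ELV} H.~Esnault, M.~Levine, E.~Viehweg, \emph{Chow groups of projective varieties of
very small degree}, Duke Math.\ J.\ \textbf{87} (1997), 29--58.
\bibitem{FKW} B.~Farb, M.~Kisin, J.~Wolfson, \emph{Essential dimension via prismatic cohomology},
Duke Math.\ J.\ \textbf{173} (2024).
\bibitem{Green} M.~Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi map},
J.~Differential Geom.\ \textbf{29} (1989), 545--555.
\bibitem{Griffiths} P.~Griffiths, \emph{On the periods of certain rational integrals, I, II},
Ann.\ of Math.\ (2) \textbf{90} (1969), 460--541.
\bibitem{Harris} B.~Harris, \emph{Homological versus algebraic equivalence in a Jacobian}, Proc.\
Nat.\ Acad.\ Sci.\ USA \textbf{80} (1983), 1157--1158.
\bibitem{Kimura} S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math.\
Ann.\ \textbf{331} (2005), 173--201.
\bibitem{Laterveer} R.~Laterveer, \emph{Algebraic varieties with small Chow groups}, J.~Math.\
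Kyoto Univ.\ \textbf{38} (1998), 673--694.
\bibitem{Messing} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with
applications to abelian schemes}, Lecture Notes in Math.\ \textbf{264}, Springer, 1972.
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions},
\url{https://dlmf.nist.gov}.
\bibitem{Otsubo} N.~Otsubo, \emph{On the Abel--Jacobi maps of Fermat Jacobians}, Math.\ Z.\
\textbf{270} (2012), 423--444; arXiv:1003.0357.
\bibitem{RS} A.~Rosenschon, V.~Srinivas, \emph{The Griffiths group of the generic abelian
$3$-fold}, in: Cycles, motives and Shimura varieties, Tata Inst.\ Fund.\ Res., 2010, 449--467.
\bibitem{Scavia} F.~Scavia, \emph{Varieties over $\overline{\mathbb Q}$ with infinite Chow groups
modulo almost all primes}, J.~London Math.\ Soc.\ (2) \textbf{110} (2024).
\bibitem{Schoen86} C.~Schoen, \emph{Complex multiplication cycles on elliptic modular
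threefolds}, Duke Math.\ J.\ \textbf{53} (1986), 771--794.
\bibitem{Schoen99} C.~Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety
over the algebraic closure of a finite field}, J.~Amer.\ Math.\ Soc.\ \textbf{12} (1999),
795--838.
\bibitem{Schoen02} C.~Schoen, \emph{Complex varieties for which the Chow group mod $n$ is not
finite}, J.~Algebraic Geom.\ \textbf{11} (2002), 41--100.
\bibitem{Scholze} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum
Math.\ Pi \textbf{1} (2013), e1; corrigendum, \textbf{4} (2016), e6.
\bibitem{ScholzeSurvey} P.~Scholze, \emph{Perfectoid spaces: a survey}, in: Current developments
in mathematics 2012, Int.\ Press, 2013, 193--227.
\bibitem{Serre} J.-P.~Serre, \emph{Zeta and $L$ functions}, in: Arithmetical algebraic geometry
(Purdue, 1963), Harper \& Row, 1965, 82--92.
\bibitem{Shioda} T.~Shioda, \emph{The Hodge conjecture for Fermat varieties}, Math.\ Ann.\
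\textbf{245} (1979), 175--184.
\bibitem{SK} T.~Shioda, T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math.\ J.\ (2)
\textbf{31} (1979), 97--115.
\bibitem{Totaro} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann.\
of Math.\ (2) \textbf{183} (2016), 363--375.
\bibitem{Voisin} C.~Voisin, \emph{The Griffiths group of a general Calabi--Yau threefold is not
finitely generated}, Duke Math.\ J.\ \textbf{102} (2000), 151--186.
\end{thebibliography}
\end{document}
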